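\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theoremintro}{Theorem}
\newtheorem{corintro}[theoremintro]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\Hom}{Hom}

\title{On the distance from a finite vertex transitive graph\\ to a flat torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite connected vertex transitive graph with $N$ vertices and diameter $D$ is at Gromov--Hausdorff distance at most $\sqrt D\exp\bigl((\log N)^{1/2+o(1)}\bigr)$ from a torus with an invariant Finsler metric. This extends the approximation by tori found by Benjamini, Finucane and Tessera from the range $N=O(D^q)$ to the range $N\le\exp((\log D)^{2-\eps})$. The proof is effective and uses neither the structure theorem for approximate groups nor the classification of finite simple groups. It also shows that every non-abelian finite simple group $G$ has diameter at most $\exp\bigl((\log|G|)^{1/2+o(1)}\bigr)$. Examples show that the power of $D$ cannot be lowered, and that the second factor cannot be replaced by $\exp((\log N)^{1/3})$.
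\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Approximating transitive graphs by tori}

By a \emph{flat torus} we mean the quotient of a finite dimensional normed space by a lattice, with the quotient metric. A point counts as a flat torus. Benjamini, Finucane and Tessera \cite[Theorem 1]{BFT} considered finite connected vertex transitive graphs $X_n$ whose diameters $D_n$ tend to infinity and satisfy $|X_n|=O(D_n^q)$. They proved that, after division of the metric by $D_n$, a subsequence converges to a flat torus for the Gromov--Hausdorff distance $\dGH$.

Our main result has no hypothesis on the volume. For $N\ge3$ put
$$\Lambda(N)=\exp\Bigl(C\sqrt{\log N}\,(\log\log N)^{9}\Bigr),$$
where $C$ is a sufficiently large absolute constant, which can be computed from the proof.

\begin{theoremintro}\label{thm:main}
Let $X$ be a finite connected vertex transitive graph with $N$ vertices and diameter $D\ge2$. For every $r\ge\sqrt D$ there is a flat torus $\T$ of dimension at most $\log N/\log r$ such that
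$$\dGH(X,\T)\le\Lambda(N)\,r.$$
\end{theoremintro}

We deduce it from a statement about the automorphism group.

\begin{theoremintro}\label{thm:alg}
In the setting of Theorem \ref{thm:main}, let $G$ be a transitive group of automorphisms of $X$ and let $m=\lfloor\log N/\log r\rfloor$. There is a normal subgroup $H$ of $G$, with orbits of diameter at most $\Lambda(N)r$, such that $G/H$ has an abelian normal subgroup which is generated by $m$ elements and has index at most $(2m)!$.
\end{theoremintro}

For sequences of graphs we obtain the following.

\begin{corintro}\label{cor:limit}
Let $X_n$ be finite connected vertex transitive graphs with diameters $D_n\to\infty$.
\begin{itemize}
\item[(i)] If $\log|X_n|\le(\log D_n)^2/(\log\log D_n)^{19}$, then there are flat tori $\T_n$ with $\dGH(X_n,\T_n)\le D_n^{1/2+o(1)}$.
\item[(ii)] If $|X_n|=O(D_n^q)$, then a subsequence of the graphs $X_n$, rescaled by their diameters, converges to a flat torus of dimension at most $q$.
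\end{itemize}
\end{corintro}

Part (ii) is the theorem of \cite{BFT}, with the dimension bound of \cite{TT1}. Two examples explain the form of part (i).

\begin{itemize}
\item Take $(\Z/n\Z)^{k_n}$ with generating set $\{-1,0,1\}^{k_n}$, where $k_n\to\infty$ as slowly as we like. No rescaled subsequence converges. So beyond polynomial volume the tori must be allowed to vary with $n$.
\item The Heisenberg group over $\Z/n\Z$ has order $n^3$ and diameter comparable to $n$. Its distance to flat tori is not $o(\sqrt n)$ (see \S\ref{sec:heis}). So the exponent $1/2$ in (i), and hence in Theorem \ref{thm:main}, is optimal.
\end{itemize}

\subsection{An elementary proof, and finite simple groups}

The proof in \cite{BFT} rests on the theorem of Breuillard, Green and Tao \cite{BGT}, which is ineffective. A proof that avoids this theorem is asked for in \cite[\S1.2]{BFT}, even for small $q$. Corollary \ref{cor:limit}(ii) provides one for all $q$. We use only linear algebra, Gaussian vectors and textbook group theory. The same argument gives the following bound.

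\begin{corintro}\label{cor:simple}
If a non-abelian simple group of automorphisms acts transitively on a connected graph with $N$ vertices, then the graph has diameter at most $\Lambda(N)$. In particular, every connected Cayley graph of a non-abelian finite simple group $G$ has diameter at most $\Lambda(|G|)$.
\end{corintro}

Babai's conjecture \cite{BS} predicts $(\log|G|)^{O(1)}$. Without the classification, the previous bound was $O_\eps(|G|^\eps)$ with an ineffective constant \cite{BT}. Bounds much better than ours are known for alternating groups \cite{HS} and in bounded rank. For $\mathrm{PSL}_n(p)$ in large rank the best bounds we know of are $p^{O(n\log^2n)}$ \cite{HMPQ} and, when $p>n$, $(\log|G|)^{O(n^4)}$ \cite{BDH}; see the account in \cite{EMST}. When $\log p$ is about $n^3$, both give $\exp((\log|G|)^{4/5+o(1)})$. So Corollary \ref{cor:simple} appears to be new even if the classification is allowed.

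\subsection{How large must the error be?}

One would like to replace $\Lambda(N)$ in Theorem \ref{thm:main} by a power of $\log N$. This is impossible.

\begin{theoremintro}\label{thm:lower}
\leavevmode
\begin{itemize}
\item[(i)] There are $c>0$ and connected Cayley graphs with $N\to\infty$ vertices and diameter $D$ whose distance to every flat torus is at least $\sqrt D\exp\bigl(c(\log N\log\log N)^{1/3}\bigr)$.
\item[(ii)] For every $a>0$ there are $c_a>0$ and connected Cayley graphs with $N\to\infty$ and $D\ge(\log N)^a$ whose distance to every flat torus is at least $c_aD$.
\end{itemize}
\end{theoremintro}

Thus the infimum of the exponents $\alpha$ for which the error $\sqrt D\exp(O((\log N)^\alpha))$ is always attainable lies between $1/3$ and $1/2$. We do not determine it.

\subsection{Earlier work and ideas of the proof}

The closest results are those of Breuillard and Tointon \cite{BT} for Cayley graphs and of Tessera and Tointon \cite{TT2} for vertex transitive graphs. For fixed $q$ and $\eps$, they find a normal subgroup with orbits of diameter $D^{1/2+\eps}$ and virtually abelian quotient, as soon as $N\le D^q\deg(X)$ and $D$ is large. Sharp bounds on dimension and index in the polynomial range are developed in \cite{TT1,TT3}, and further work on scaling limits is announced in \cite{TT3}. All of these results use \cite{BGT}, so their thresholds on $D$ are ineffective and they give no explicit superpolynomial range. On the other hand, they allow the factor $\deg(X)$ to be arbitrarily large, a case that our theorems do not cover. The finitary Gromov theorem of Shalom and Tao \cite{ST} is effective, but its bound on the index depends on the radius of the ball, and it does not give the reduction needed here.

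The main step of our proof is to find an abelian normal subgroup generated by elements that move a vertex very little. We start from an almost invariant vector in $\ell^2(X)$. By maximizing a random linear form over its orbit, we show that the group acts near this vector almost as a group of Euclidean motions of small dimension. Iterated commutators of motions with small rotational part then either vanish or move the vector less than before, and in the second case we repeat the argument.

Several of the ingredients have well known sources. The use of harmonic maps goes back to Kleiner \cite{Kl} and Ozawa \cite{Oz}, and the pigeonhole argument on determinants to \cite{CM,Kl}. The random linear form is a variant of the Alexandrov--Bakelman--Pucci argument \cite[Chapter 9]{GT}. Shrinking commutators and choosing a smallest element are the classical methods of Jordan and Bieberbach, also used in \cite{ST,BGT}. Short generators for the derived series are obtained from a lemma of Milnor, as in \cite{EMST}. That commutators shorten a central subgroup to length about $\sqrt D$ is the source of the exponent $1/2$ in \cite{BT} as well.

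\subsection{Organization}

Section \ref{sec:prelim} collects preliminary lemmas. In Section \ref{sec:proof} we bound the order of the group (\S\ref{sec:order}), linearize the action (\S\ref{sec:lin}) and find an abelian normal subgroup (\S\ref{sec:step}). Theorem \ref{thm:alg} follows in \S\ref{sec:alg} and Theorem \ref{thm:main} in \S\ref{sec:torus}. Section \ref{sec:lower} contains the lower bounds, and Section \ref{sec:open} some open problems.

\medskip
\noindent{\bf Note to the reader:} The proof of Corollary \ref{cor:simple} is complete at the end of \S\ref{sec:step}. Section \ref{sec:lower} is independent of the rest.

\medskip
\noindent{\bf Notation:} In Sections \ref{sec:prelim} and \ref{sec:proof}, $N$ is an upper bound for the number of vertices of every graph considered. We assume that $N$ exceeds a large absolute constant. For smaller $N$ we may arrange that $\Lambda(N)\ge N$, which makes the upper bounds trivial. We put
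$$L=\log N,\qquad \omega=\bigl\lceil e^{\sqrt{L\log L}}\bigr\rceil,\qquad \lambda=\omega^{10},\qquad i_0=\lceil\log_2\log L\rceil,\qquad \theta=\lambda^{256^{i_0}}.$$
Then $\omega$ exceeds any fixed power of $L$, and $\theta$ exceeds any fixed power of $\lambda$. Since $256^{i_0}\le256(\log L)^8$, we have $\log\theta\le L$ and $\theta^9\le\Lambda(N)$. We write $g^x=x^{-1}gx$ and $[g,h]=g^{-1}h^{-1}gh$. Norms of operators are operator norms unless marked otherwise.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lengths and quotients}

Let a finite group $G$ act transitively on a connected graph $X$, with base vertex $o$. We set $|g|=d(o,go)$ and $B(r)=\{g\in G:|g|\le r\}$, and write $B_X(r)$ for the ball of radius $r$ about $o$ in $X$. The length $|\cdot|$ is symmetric and subadditive, and $B(1)^n=B(n)$ for $n\ge1$.

If $H$ is normal, all its orbits have diameter $\max_{h\in H}|h|$. The group $G/H$ acts on the quotient graph $X/H$, with length $|gH|=\min_{h\in H}|gh|$. The projection $X\to X/H$ changes distances by at most the diameter of an orbit.

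We call $G$ \emph{$R$-reduced} if $B(R)$ contains no non-trivial normal subgroup. A reduced group acts faithfully.

\begin{lemma}\label{lem:reduce}
For every $R$ there is a normal subgroup $H\subset B(2LR)$ such that $G/H$, acting on $X/H$, is $R$-reduced.
\end{lemma}
\begin{proof}
Start with $H=1$. While $G/H$ is not $R$-reduced, replace $H$ by a larger normal subgroup contained in $HB(R)$. Each step either leaves the orbits unchanged, or at least doubles their size and adds at most $R$ to their diameter. The second case occurs at most $\log_2N\le2L$ times.
\end{proof}

If $G$ acts transitively on a set $Y$ and $y\in Y$, the sets $B(1)^ny$ increase strictly until they fill $Y$. We use this in three ways.
\begin{itemize}
\item An element $g$ has at most $k$ conjugates if and only if $\{g^x:|x|\le k\}$ has at most $k$ elements, and then this set is its conjugacy class.
\item A subgroup $\Gamma$ of index at most $k$ has coset representatives of length less than $k$.
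\item Hence, by Schreier rewriting, if $X$ has diameter at most $D$ with $D\ge1$, every element of such a $\Gamma$ is a product of at most $D$ elements of $\Gamma\cap B(2k)$.
\end{itemize}

\subsection{Normal closures and commutators}

The following is Milnor's lemma, in the form used in \cite[\S3]{EMST}.

\begin{lemma}\label{lem:milnor}
Let $J$ be a group with $\log_2|J|\le\lambda$, generated by a symmetric set $\Sigma\ni1$. Let $Z\subset\Sigma^n$ have normal closure $E$, and put
$$Z_0=\{z^x:z\in Z,\ x\in\Sigma^\lambda\},\qquad Z_{j+1}=\{[z,z']^x:z,z'\in Z_j,\ x\in\Sigma^\lambda\}.$$
Then $Z_j$ generates the $j$-th derived subgroup $E^{(j)}$, and $Z_j\subset\Sigma^{4^j(n+3\lambda)}$.
\end{lemma}
\begin{proof}
The subgroups $\langle z^x:z\in Z,x\in\Sigma^k\rangle$ increase with $k$. For some $k\le\lambda$ the $k$-th and $(k+1)$-st coincide, and are then normal. So $Z_0$ generates $E$. Since $E^{(j+1)}$ is the normal closure of the commutators of any generating set of $E^{(j)}$, induction gives the first claim. The maximal lengths $n_j$ satisfy $n_0\le n+2\lambda$ and $n_{j+1}\le4n_j+2\lambda$, which gives the second.
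\end{proof}

We shall quote these standard facts about finite groups; for the first three see \cite{Is}.
\begin{itemize}
\item[(F1)] An abelian subnormal subgroup lies in a nilpotent normal subgroup.
\item[(F2)] Distinct non-abelian simple subnormal subgroups centralize each other.
\item[(F3)] If $E$ is nilpotent and $E^{(j)}\ne1$, then $2^j$ is at most the class of $E$, hence at most $\log_2|E|$.
\item[(F4)] A finite subgroup of $\mathrm{GL}_m(\Z)$ has order at most $(2m)!$ (Minkowski, see \cite[p.~175]{Ne}).
\item[(F5)] If $4^n>|K|$, every element of $[K,K]$ is a product of $n$ commutators \cite{Ga}.
\end{itemize}
For (F5), recall that the number of such expressions for $k$ is $|K|^{2n-1}\sum_\chi\chi(k)\chi(1)^{1-2n}$. The linear characters contribute at least $1$ to the sum, and the others at most $|K|4^{-n}$ in absolute value.

We also use the \emph{packing bound}: in a normed space of dimension $k$, a family of points of the unit ball at mutual distances at least $t$ has at most $(1+2/t)^k$ members.

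\subsection{An averaging operator}\label{sec:kernel}

For $\ell\ge1$ put $w_x(y)=\max\{e^{-d(x,y)/\ell}-N^{-2},0\}$. This vanishes when $d(x,y)\ge2\ell L$. For adjacent $x,x'$ we have $|w_x-w_{x'}|\le\frac2\ell(w_x+N^{-2})$ pointwise, and therefore
\begin{equation}\label{eq:lip}
\|w_x-w_{x'}\|_p\le\frac{4\,d(x,x')}{\ell}\,\|w_o\|_p\qquad(x,x'\in X,\ p=1,2).
\end{equation}
The kernel $P(x,y)=w_x(y)/\|w_o\|_1$ is symmetric, stochastic and $G$-invariant. Let $V_\ell\subset\ell^2(X)$ be the sum of its eigenspaces for eigenvalues of modulus at least $1/2$.

\begin{lemma}\label{lem:kernel}
If $g$ acts trivially on $V_\ell$, then $|g|\le5\ell L^2$.
\end{lemma}
\begin{proof}
Let $k=\lceil L\rceil$, and expand $P^{2k}(o,go)$ in an orthonormal basis of eigenfunctions containing a constant function. The terms from $V_\ell$ are non-negative, and the constant one is at least $1/N$. The remaining terms sum to at most $4^{-k}<1/N$ in absolute value. So $P^{2k}(o,go)>0$ and $|g|\le4k\ell L$.
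\end{proof}

\subsection{Finite abelian groups}

Let $A$ be an abelian group of order at most $N$, let $S\subset A$ be symmetric, and let $\rho\ge4L$. Characters take values in $\R/\Z$. We write $\tilde\chi(a)\in(-\frac12,\frac12]$ for the lift of $\chi(a)$, and $|\chi(a)|$ for its absolute value. Put
$$\X(S,\rho)=\{\chi\in\hat A:\ |\chi(s)|\le1/\rho\text{ for all }s\in S\}.$$
Let $\Xi(S,\rho)\subset\R^S$ be the group generated by the vectors $\tilde\chi|_S$ with $\chi\in\X(S,\rho)$. It is discrete, since it lies in $|A|^{-1}\Z^S$. Part (b) of the next lemma is Bogolyubov's argument, and part (c) is that of \cite{ES}.

\begin{lemma}\label{lem:abelian}
\leavevmode
\begin{itemize}
\item[(a)] The rank of $\Xi(S,\rho)$ is at most $L/\log(\rho/2L)$.
\item[(b)] If $S$ generates $A$ and $|\chi(a)|\le1/4$ for all $\chi\in\X(S,\rho)$, then $a$ is a product of at most $10\rho L^2$ elements of $S$.
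\item[(c)] A product of at most $D$ elements of $S$ can be rewritten as such a product with at most $2L$ distinct factors.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $\chi_1,\dots,\chi_m\in\X(S,\rho)$ have linearly independent lifts on $S$. The characters $\sum n_i\chi_i$ with $0\le n_i<\rho/m$ are distinct, because the difference of two of them lifts to a non-zero vector of sup norm less than $1$. So $\lceil\rho/m\rceil^m\le N$. This is false for $m=\lfloor2L\rfloor$. Hence the rank $m$ is less than $2L$, and $(\rho/2L)^m\le N$.

(b) Consider $P$ on the Cayley graph of $(A,S)$, with $\ell=2\rho$. Its eigenfunctions are the $e^{2\pi i\chi}$. If the eigenvalue has modulus at least $1/2$, then \eqref{eq:lip} gives $\frac12|e^{2\pi i\chi(s)}-1|\le2/\rho$ for $s\in S$, so $\chi\in\X(S,\rho)$ and $\cos2\pi\chi(a)\ge0$. The proof of Lemma \ref{lem:kernel} now shows that $P^{2k}(1,a)>0$.

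(c) Take such a product with as few distinct factors as possible. If there are more than $\log_2N$, two disjoint sets $U,U'$ of them have the same product, with $|U|\ge|U'|$ and $U\ne\emptyset$. Replacing $U$ by $U'$ repeatedly eliminates a factor without lengthening the product, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:alg}}\label{sec:proof}

\subsection{Bound on the order of the group}\label{sec:order}

The stabilizer of a vertex can be exponentially large in $N$. We first show that this does not happen for reduced groups.

\begin{proposition}\label{prop:order}
If $G$ is $\lambda$-reduced, then $\log_2|G|\le\lambda$.
\end{proposition}
\begin{proof}
\emph{Step 1: a scale.} Let $j_0=\lfloor\log\omega/\log L\rfloor$, so that $N^{1/j_0}\le\omega^2$. Among the radii $\omega^3L^{6j}$ with $0\le j<j_0$ there is one, say $\rho$, with
$$|B_X(L^6\rho)|\le\omega^2|B_X(\rho)|.$$
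Note that $\omega^3\le\rho\le\omega^9$. Take $\ell=48\rho$ and $V=V_\ell$. Since $5\ell L^2\le\lambda$, Lemma \ref{lem:kernel} shows that $G$ acts faithfully on $V$.

Let $F(x)$ be the orthogonal projection of $\delta_x$ to $V$. The map $F$ is equivariant, and $\sum_xF(x)F(x)^*$ is the identity of $V$. Put
$$Q_n=\sum_{x\in B_X(n)}F(x)F(x)^*,\qquad\text{so that}\qquad\langle Q_nf,f\rangle=\sum_{x\in B_X(n)}f(x)^2.$$

\emph{Step 2: few large eigenvalues.} Let $k=\lceil L^3\rceil$ and $M=k\omega^2$. A maximal subset $\mathcal N$ of $B_X(L^5\rho)$ with mutual distances greater than $2\rho$ has at most $\omega^2$ points. For $f\in V$ put $f_i=P^{-i}f$, and suppose that $f_0,\dots,f_{k-1}$ vanish on $\mathcal N$. These are at most $M$ linear conditions on $f$.

Let $B_i=B_X(\ell+3i\ell L)$, which lies in $B_X(L^5\rho)$ for $i\le k$. For $i<k$ and $x\in B_i$, pick $z\in\mathcal N$ within $2\rho$ of $x$. By \eqref{eq:lip},
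$$|f_i(x)|=|Pf_{i+1}(x)-Pf_{i+1}(z)|\le\tfrac16\max_{B_{i+1}}|f_{i+1}|.$$
Since $\|f_k\|_2\le2^k\|f\|_2$, we get $|f|\le3^{-k}\|f\|_2$ on $B_X(\ell)$. Hence for $n\le\ell$ the operator $Q_n$ has at most $M$ eigenvalues above $N9^{-k}$.

\emph{Step 3: a gap.} Consider the equivalence relation on $X$ generated by the pairs with $\|F(x)-F(y)\|\le N^{-3i}$. Its classes all have the same size, which at least halves whenever the relation changes. So for some $1\le i\le\log_2N+1$ the relations for $i$ and $i+1$ agree. With $\sigma=N^{-3i-2}\ge e^{-5L^2}$, this gives
\begin{equation}\label{eq:gap}
\|F(x)-F(y)\|\le N^2\sigma\quad\Longrightarrow\quad\|F(x)-F(y)\|\le\sigma.
\end{equation}
Say that $g$ is \emph{negligible at $x$} if $\|F(gx)-F(x)\|\le\sigma$.

\emph{Step 4: propagation.} The non-negative quantity $\log\det(I+\sigma^{-2}Q_n)$ increases with $n$. By Step 2 it is at most $11ML^2<\ell-2$ for $n\le\ell$. So for some $n\le\ell-1$ it increases by at most $1$ from $n$ to $n+1$. As $Q_n\le Q_{n+1}$, this implies
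$$Q_{n+1}\le e\,(Q_n+\sigma^2I).$$
If $g$ is negligible on $B_X(n)$, then
$$\sum_{x\in B_X(n+1)}\|F(gx)-F(x)\|^2=\tr\bigl((g-I)Q_{n+1}(g-I)^*\bigr)\le5eN\sigma^2.$$
By \eqref{eq:gap}, $g$ is negligible on $B_X(n+1)$. By transitivity the same implication holds for balls with any centre, so $g$ is negligible everywhere. By \eqref{eq:gap} again, so are all its powers. Hence $\|g^j-I\|^2\le N\sigma^2<1$ on $V$ for all $j$, which forces $g=1$.

\emph{Step 5: counting.} Let $W$ be the sum of the eigenspaces of $Q_n$ for eigenvalues above $\sigma^2/16$. It is invariant under the stabilizer $G_o$ and has dimension at most $M$. Each $F(x)$ with $x\in B_X(n)$ has norm at most $1$ and lies within $\sigma/4$ of $W$. So if $g\in G_o$ and $\|(g-I)|_W\|\le\sigma/2$, then $g$ is negligible on $B_X(n)$, and $g=1$. The packing bound gives $|G_o|\le(1+4/\sigma)^{M^2}$, and therefore $\log_2|G|\le\lambda$.
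\end{proof}

\subsection{Linearization}\label{sec:lin}

Let $J$ be a finite group of orthogonal transformations of a Euclidean space, and let $v$ be a vector with $|Jv|\le N$ and stabilizer $J_v$. For $\alpha>0$ put
$$U(\alpha)=\{g\in J:\|gv-v\|\le\alpha\},\qquad\beta(\alpha)=\log|U(\alpha)v|\le L.$$
The next lemma produces an approximate tangent space to the orbit, whose dimension is controlled by $\beta$.

\begin{lemma}\label{lem:lin}
Let $\tau\ge\lambda$ be an integer. Let $\mu$ be a symmetric, $J_v$-bi-invariant probability measure on $U(\alpha)$ with $\mu(J_v)\ge1/2$. There are a $J_v$-fixed vector $u$ with $\|u-v\|\le\tau^{12}\alpha$, and a $J_v$-invariant subspace $W$ with
$$\dim W\le\frac{2\beta(3\tau^{12}\alpha)+4}{\log\tau},$$
such that, for $s$ distributed according to $\mu$ and $\Pi$ the orthogonal projection to $W$,
$$\E\|su-u\|^2\le\alpha^2,\qquad\E\|s\Pi-\Pi s\|^2\le L^3/\tau,\qquad\E\|(I-\Pi)(su-u)\|\le L\alpha/\tau.$$
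\end{lemma}
\begin{proof}
Rescale $v$ so that $\alpha=1$, and write $\beta=\beta(3\tau^{12})$.

\emph{Step 1: smoothing.} The operator $M=\E s$ is self-adjoint, and the assumptions on $\mu$ give $0\le M\le I$. Put $u=M^{\tau^{12}}v$. Then $u$ is $J_v$-fixed and $\|u-v\|\le\tau^{12}$. We have $2\langle(I-M)v,v\rangle=\E\|sv-v\|^2\le1$, and $(1-t)t^{2n}\le1/n$ on $[0,1]$. So the spectral theorem gives
\begin{equation}\label{eq:smooth}
\E\|su-u\|^2=2\langle(I-M)u,u\rangle\le1,\qquad\|(I-M)u\|\le\tau^{-6}.
\end{equation}
Let $s_1,s_2,\dots$ be independent with law $\mu$. Let $K$ be independent of them, with $\PP(K=k)=\tau^{-1}(1-\tau^{-1})^k$ for $k\ge0$. Put
$$\xi=s_1\cdots s_K(s_{K+1}u-u),\qquad Q=\E\frac{\xi\xi^*}{\|\xi\|},\qquad Q_0=\E\frac{(su-u)(su-u)^*}{\|su-u\|},$$
with the convention $0/0=0$. The law of $\xi$ is $J_v$-invariant, and
\begin{equation}\label{eq:rec}
Q=\tau^{-1}Q_0+(1-\tau^{-1})\,\E\,sQs^{-1}.
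\end{equation}

\emph{Step 2: a random linear form.} We claim that
\begin{equation}\label{eq:det}
\log\det(I+\tau^4Q)\le b:=2\beta+4.
\end{equation}
Let $\gamma$ be a standard Gaussian vector, and let $\kappa=3\sqrt L$. Below, $\E$ averages over the $s_i$ and $K$ only. Call $\gamma$ \emph{typical} if $|\langle\gamma,z\rangle|\le\kappa\|z\|$ for every $z$ of the form $gu-hu$ or $g(I-M)u$ with $g,h\in J$. There are at most $2N^2$ such vectors, so $\gamma$ is typical with probability at least $1-1/(4N)$.

Fix a typical $\gamma$, put $p=\gamma+\tau^{-6}u$, and choose $x\in J$ maximizing $\langle p,xu\rangle$. Comparing $x$ with the identity gives
$$\tfrac12\tau^{-6}\|xu-u\|^2\le\langle\gamma,xu-u\rangle\le\kappa\|xu-u\|.$$
Thus $\|xu-u\|\le2\kappa\tau^6$, and in particular $x\in U(3\tau^{12})$. By maximality the variables $\phi_k=\langle p,\,xu-xs_1\cdots s_ku\rangle$ are non-negative. Their means are
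$$\E\phi_k=\langle\gamma,x(I-M^k)u\rangle+\tau^{-6}\langle u-xu,\,x(I-M^k)u\rangle+\tau^{-6}\langle u,(I-M^k)u\rangle.$$
The vector $x(I-M^k)u$ is a sum of $k$ averages of vectors $g(I-M)u$. So by \eqref{eq:smooth} the three terms are at most $\kappa k\tau^{-6}$, $2\kappa k\tau^{-6}$ and $k\tau^{-6}$. Since $|\langle p,x\xi\rangle|\le\phi_K+\phi_{K+1}$ and $\E(2K+1)\le2\tau$, we conclude that $p\in x\mathcal K$, where
$$\mathcal K=\{z:\ \E|\langle z,\xi\rangle|\le8\kappa\tau^{-5}\}.$$

The set $\mathcal K$ is closed, convex, symmetric and $J_v$-invariant. So there are at most $e^\beta$ sets $x\mathcal K$ with $x\in U(3\tau^{12})$, and $p$ lies in one of them with probability at least $1/2$. Anderson's inequality \cite{An} states that the standard Gaussian measure of a symmetric convex set is at least that of any of its translates. It gives $\PP(\gamma\in\mathcal K)\ge e^{-\beta}/2$. As $e^\beta\le N$, with probability at least $e^{-\beta}/4$ the vector $\gamma$ is both typical and in $\mathcal K$. In that event
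$$\langle Q\gamma,\gamma\rangle\le\kappa\,\E|\langle\gamma,\xi\rangle|\le72L\tau^{-5}\le\tau^{-4}.$$
The Gaussian mean of $\exp(-\tau^4\langle Q\gamma,\gamma\rangle/2)$ equals $\det(I+\tau^4Q)^{-1/2}$, and we have shown that it is at least $e^{-1/2-\beta}/4$. This proves \eqref{eq:det}.

\emph{Step 3: the subspace.} Let $q_1\ge q_2\ge\cdots$ be the eigenvalues of $Q$, with orthonormal eigenvectors $e_i$. By \eqref{eq:det}, at most $b/\log\tau\le b-1$ of them are at least $\tau^{-3}$. So $[\tau^{-3},2\tau^{-3}]$ contains an open interval of length $\tau^{-3}/b$ with no eigenvalue. Let $q_1,\dots,q_m$ be the eigenvalues above this interval, and let $W$ be spanned by $e_1,\dots,e_m$. It is $J_v$-invariant and $m\le b/\log\tau$.

For $q\le2\tau^{-3}$, concavity gives $q\le2\tau^{-3}\log(1+\tau^4q)$. Hence $\sum_{j>m}q_j\le2b\tau^{-3}$. By \eqref{eq:rec} we have $Q_0\le\tau Q$, so the Cauchy--Schwarz inequality yields
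$$\E\|(I-\Pi)(su-u)\|\le\bigl(\tr(I-\Pi)Q_0\bigr)^{1/2}\bigl(\E\|su-u\|\bigr)^{1/2}\le\sqrt{2b}/\tau\le L/\tau.$$
Finally, the matrix $p_{ij}=\E\langle se_i,e_j\rangle^2$ is symmetric and stochastic. By \eqref{eq:rec}, $\E\,sQs^{-1}-Q\le Q/(\tau-1)$. Taking the trace on $W^\perp$ we find
$$\frac{\tau^{-3}}{b}\sum_{i\le m<j}p_{ij}\le\sum_{i\le m<j}p_{ij}(q_i-q_j)=\tr(I-\Pi)(\E\,sQs^{-1}-Q)\le\frac{2b\tau^{-3}}{\tau-1}.$$
For the Hilbert--Schmidt norm this gives $\E\|s\Pi-\Pi s\|_{\mathrm{HS}}^2=2\sum_{i\le m<j}p_{ij}\le4b^2/(\tau-1)\le L^3/\tau$.
\end{proof}

\subsection{Main step: an abelian normal subgroup}\label{sec:step}

We keep the notation of \S\ref{sec:lin}.

\begin{lemma}\label{lem:step}
Suppose that $\log_2|J|\le\lambda$ and that $U(\eps)$ generates $J$. Then one of the following holds.
\begin{itemize}
\item[(a)] $J=U(\theta\eps)$.
\item[(b)] $U(\theta\eps)$ contains a non-trivial element of an abelian normal subgroup of $J$.
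\item[(c)] There are a non-trivial normal subgroup $J'$ and a vector $u$, with $\|u-v\|\le\theta\eps$ and $|J'u|\le N$, such that $J'$ is generated by elements moving $u$ by at most $\eps/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Assume that (a) fails. Then the sets $U(j\eps)v$ increase strictly for $j\le\lambda$, so $\beta(\lambda\eps)\ge\log\lambda$.

\emph{Step 1: a scale.} For $0\le i\le i_0$ put
$$n_i=\lambda^{256^i}\le\theta,\qquad t_i=\log n_i,\qquad\beta_i=\beta(n_i\eps),\qquad x_i=256^4\beta_i/t_i^2.$$
Then $x_0\ge1/L$ and $x_{i_0}\le L/t_0^2<1/e$. If $x_{i+1}>\sqrt{x_i}$ held for all $i<i_0$, we would get $x_{i_0}\ge L^{-2^{-i_0}}\ge1/e$. So we can fix $i<i_0$ with $x_{i+1}^2\le x_i$, that is,
\begin{equation}\label{eq:scale}
\beta_{i+1}^2/t_i^2\le\beta_i.
\end{equation}
Put $\alpha=n_i\eps$, $\tau=n_i^{18}$ and $\delta=\tau^{-1/3}$. Note that $3\tau^{12}\alpha\le n_{i+1}\eps\le\theta\eps$.

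\emph{Step 2: good generators.} Since $[J:J_v]\le N$, we can choose at most $2L$ elements of $U(\eps)$ that generate $J$ together with $J_v$. Let $\nu$ be the average of the uniform measures on the $J_v$-double cosets of these elements and of their inverses. Let $\mu$ be the combination, with weights $\frac12,\frac14,\frac14$, of the uniform measure on $J_v$, the uniform measure on $U(\alpha)$, and $\nu$. Lemma \ref{lem:lin} provides $u$, $W$ and $\Pi$. The dimension $m$ of $W$ is at most $\beta_{i+1}/(6t_i)$, so $m^2\le\beta_i/36$ by \eqref{eq:scale}.

Write $b(g)=gu-u$, so that $b(gh)=b(g)+gb(h)$. Let $\Sigma$ be the set of $s\in U(\alpha)$ such that both $s$ and $s^{-1}$ satisfy
$$\|b(s)\|\le L\alpha,\qquad\|s\Pi-\Pi s\|\le\delta,\qquad\|(I-\Pi)b(s)\|\le\delta\alpha.$$
It is a union of double cosets of $J_v$. By Markov's inequality its complement has $\mu$-measure at most $3L^{-2}$. Each chosen double coset has measure at least $1/(16L)$, so $\Sigma$ contains them all, contains $J_v$, and generates $J$. It also contains at least half of $U(\alpha)$. Hence
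$$|\Sigma|\ge e^{\beta_i}/2>41^{m^2}.$$

Put $n=\lambda^2$, $\eta=n\delta$ and $\zeta=nL\eta\alpha$. Then $\eta\le1/100$ and $48\zeta=48L\lambda^4n_i^{-5}\eps\le\eps/2$. For $g\in\Sigma^n$ the cocycle identity gives
\begin{equation}\label{eq:words}
\|g\Pi-\Pi g\|\le\eta,\qquad\|b(g)\|\le nL\alpha,\qquad\|(I-\Pi)b(g)\|\le2\zeta.
\end{equation}

\emph{Step 3: commutators.} Put $\rot(g)=\|(g-I)\Pi\|$. By the packing bound there are distinct $s,s'\in\Sigma$ with $\|\Pi(s-s')\Pi\|\le1/20$. Then $g_0=s^{-1}s'$ is non-trivial and $\rot(g_0)\le1/10$. Let $E$ be its normal closure, and let $Z_j$ be the sets of Lemma \ref{lem:milnor} for $Z=\{g_0\}$. With $d=\lceil\log_2\log\tau\rceil$ we have $4^{d+1}(2+3\lambda)\le n$, so $Z_0,\dots,Z_{d+1}\subset\Sigma^n$.

For $z,z',x\in\Sigma^n$, the identity $zz'-z'z=(z-I)(z'-I)-(z'-I)(z-I)$ and \eqref{eq:words} give
$$\rot([z,z'])\le2\rot(z)\rot(z')+4\eta,\qquad\rot(z^x)\le\rot(z)+2\eta.$$
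By induction $\rot\le\max\{2^{-2^j-2},12\eta\}$ on $Z_j$. In particular $\rot\le12\eta$ on $Z_d$, and also on the commutators of elements of $Z_d$.

If $\rot(z)\le12\eta$ and $g\in\Sigma^n$, then \eqref{eq:words} gives $\|(z-I)b(g)\|\le16\zeta$. So for $z,z'\in Z_d$, $c=[z,z']$ and $x\in\Sigma^\lambda$,
\begin{align*}
\|b(c)\|&=\|(z-I)b(z')-(z'-I)b(z)\|\le32\zeta,\\
\|b(c^x)\|&=\|b(c)+(c-I)b(x)\|\le48\zeta\le\eps/2.
\end{align*}
If $E^{(d+1)}\ne1$, then (c) holds with $J'=E^{(d+1)}$; here $|Ju|\le N$ because $J_v$ fixes $u$. Otherwise the last non-trivial term $E^{(j)}$ is abelian and normal in $J$. It is generated by $Z_j\subset\Sigma^n\subset U(\theta\eps)$, so (b) holds.
\end{proof}

We return to a group $G$ acting transitively on $X$.

\begin{proposition}\label{prop:abelian}
If $G\ne1$ is $\theta^3$-reduced, it has a non-trivial abelian normal subgroup generated by elements of $B(\theta^3)$.
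\end{proposition}
\begin{proof}
By Proposition \ref{prop:order}, $\log_2|G|\le\lambda$. Take $\ell=100\theta$ and $v_0=w_o/\|w_o\|_2\in\ell^2(X)$. By \eqref{eq:lip}, the elements of $B(1)$ move $v_0$ by at most $\eps_0=1/(25\theta)$.

Apply Lemma \ref{lem:step} repeatedly, starting from $J_0=G$. As long as (c) occurs we obtain non-trivial subnormal subgroups $J_k$, generated by elements that move a vector $v_k$ by at most $\eps_k=2^{-k}\eps_0$. Moreover $|J_kv_k|\le N$ and $\|v_k-v_0\|\le2/25$. We stop when (a) or (b) occurs, or when $N\eps_k\le1/25$. In the last case every element of $J_k$ moves $v_k$ by at most $1/25$.

An element $g$ that moves $v_k$ by at most $1/25$ moves $v_0$ by at most $1/5$. Then the supports of $w_o$ and $w_{go}$ meet, so $|g|\le4\ell L\le\theta^2$. Therefore either $B(\theta^2)$ contains a non-trivial element of an abelian subnormal subgroup, or it contains a non-trivial subnormal subgroup.

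In the second case it contains a simple subnormal subgroup $E$. Suppose that $E$ is non-abelian. By Lemma \ref{lem:milnor} and (F2), its normal closure is the product of at most $\lambda$ commuting conjugates $E^x$ with $|x|\le\lambda$. This product lies in $B(\lambda(\theta^2+2\lambda))\subset B(\theta^3)$, which is impossible. So the first case always holds.

By (F1), some non-trivial $g\in B(\theta^2)$ has nilpotent normal closure. The last non-trivial term of the derived series of this closure is abelian and normal in $G$. By (F3) and Lemma \ref{lem:milnor}, it is generated by elements of length at most $\lambda^2(\theta^2+3\lambda)\le\theta^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
If the diameter exceeded $\theta^3$, the simple group would be $\theta^3$-reduced, contrary to Proposition \ref{prop:abelian}.
\end{proof}

\subsection{Reduction to virtually abelian groups}\label{sec:alg}

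\begin{lemma}\label{lem:class}
Let $j_0\ge1$ and let $G$ be $\lambda^4j_0$-reduced. Let $A\ne1$ be an abelian normal subgroup generated by elements of $B(j_0)$. Then $A$ acts freely on $X$. It contains an element $b$ with $|b|\le\lambda^4j_0$, of order greater than $\lambda$, with at most $\lambda$ conjugates.
\end{lemma}
\begin{proof}
Let $\rho=\lambda^2$. For $j\ge j_0$ let $\X_j$ be the set of characters of $A$ with $|\chi|\le1/\rho$ on $A\cap B(j)$. These characters vanish on the subgroup $A_o\subset B(0)$, so they are characters of $A/A_o$, which has order at most $N$. Put $\|a\|_j=\max_{\chi\in\X_j}|\chi(a)|$. This is non-increasing in $j$, and
\begin{equation}\label{eq:conj}
\|a^x\|_{j+2|x|}\le\|a\|_j\qquad(x\in G).
\end{equation}
Let $j_1=j_0+4\lambda L$. For $j\le j_1+4L$, Lemma \ref{lem:abelian}(b) applied to $A/A_o$ gives
\begin{equation}\label{eq:short}
\|a\|_j\le1/4\quad\Longrightarrow\quad|a|\le10\rho L^2j\le\lambda^4j_0.
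\end{equation}
The subgroups $K_j=\{a:\|a\|_j=0\}$ increase with $j$ and contain $A_o$. So $K_j=K_{j+2}$ for some $j\in[j_1,j_1+4L]$. This subgroup is normal by \eqref{eq:conj}, hence trivial by \eqref{eq:short}. Therefore $K_{j_1}=1$ and $A_o=1$. As $A$ is normal, it acts freely.

For $j_0\le j\le j_1$ the number $\delta_j=\min_{a\ne1}\|a\|_j$ lies in $[1/N,1/\rho]$. So there is $j\ge j_0$ such that $j'=j+2\lambda\le j_1$ and $\delta_j\le2\delta_{j'}$. Choose $b$ with $\|b\|_j=\delta_j$. Some character takes a non-zero value of modulus at most $1/\rho$ at $b$, so $b$ has order at least $\rho$. Its length is bounded by \eqref{eq:short}.

By \eqref{eq:conj}, the conjugates $b^x$ with $|x|\le\lambda$ lie in $S=\{a:\|a\|_{j'}\le2\delta_{j'}\}$. We have $\X_{j'}\subset\X(S,\rho/2)$. So by Lemma \ref{lem:abelian}(a), the vectors $(\tilde\chi(a))_{\chi\in\X_{j'}}$ with $a\in S$ span a space of dimension $m\le L/\log\omega$. In the sup norm they have size at most $2\delta_{j'}$ and mutual distances at least $\delta_{j'}$. Hence $|S|\le5^m\le\lambda$, and $b$ has at most $\lambda$ conjugates.
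\end{proof}

Together with Proposition \ref{prop:abelian}, this gives:

\begin{corollary}\label{cor:class}
If $G\ne1$ is $\theta^4$-reduced, then $B(\theta^4)$ contains an element of order greater than $\lambda$ whose conjugates commute with each other and number at most $\lambda$.
\end{corollary}

For the rest of this subsection, $X$ has diameter at most $D$, we have $r\ge\sqrt D>1$, and $G$ is $\theta^7r$-reduced. In particular $\log_2|G|\le\lambda$. Call an abelian normal subgroup \emph{admissible} if it is generated by a conjugation invariant subset of $B(\theta^6)$.

\begin{lemma}\label{lem:index}
Let $m=\lfloor L/\log(r\omega)\rfloor$. An admissible subgroup $A$ acts freely and is generated by $m$ elements. Its centralizer has index at most $(2m)!$, and $(2m)!\le\lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:class}, $A$ acts freely, so $|A|\le N$. Let $S\subset B(\theta^6)$ be a symmetric, conjugation invariant generating set of $A$, and let $\rho=2Lr\omega$. The common kernel of the characters in $\X(S,\rho)$ is normal in $G$. By Lemma \ref{lem:abelian}(b) it lies in $B(10\rho L^2\theta^6)\subset B(\theta^7r)$, so it is trivial.

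Reduction modulo $1$ therefore defines a $G$-equivariant surjection $\Xi(S,\rho)\to\hat A$. The lattice $\Xi(S,\rho)$ has rank at most $m$, and an element of $G$ that acts trivially on it centralizes $A$. Now use (F4). Finally $m\le\sqrt{L/\log L}$, so $(2m)!\le L^{2m}\le\omega^2$.
\end{proof}

\begin{proposition}\label{prop:self}
A maximal admissible subgroup $A$ is its own centralizer.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the centralizer of $A$. It is normal, of index at most $\lambda$.

\emph{Step 1: if $K$ is normal in $G$, $A\le K\le\Gamma$ and $K\subset AB(\theta^5)$, then $K=A$.} Since $A$ is central in $\Gamma$, every commutator of elements of $K$ lies in $B(4\theta^5)$. By (F5), $[K,K]\subset B(4\lambda\theta^5)$, so $K$ is abelian.

For $s\in\Gamma\cap B(2\lambda)$, the map $k\mapsto[k,s]$ is then an endomorphism of $K$. It is trivial on $A$, so its image lies in $B(3\theta^5)$. These elements $s$ generate $\Gamma$, so $[K,\Gamma]$ is the product of these images, and at most $\lambda$ of them are needed. Thus $[K,\Gamma]\subset B(3\lambda\theta^5)$, and $\Gamma$ centralizes $K$. In particular the conjugates of the elements of $K\cap B(\theta^5)$ lie in $B(\theta^5+2\lambda)$. So $K$ is admissible, and $K=A$.

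\emph{Step 2: a new element.} Apply Lemma \ref{lem:reduce} to $G/A$ acting on $X/A$. We get a normal subgroup $K$ with $A\le K\subset AB(\theta^5)$ such that $G/K$ is $\theta^4$-reduced. By Step 1, $K\cap\Gamma=A$. If $K=G$ we are done, so assume otherwise.

Let $b_0\in B(\theta^4)$ represent the element of $G/K$ given by Corollary \ref{cor:class}, and put $b=b_0^{[G:\Gamma]}$. Then $b\in\Gamma\setminus K$ and $|b|\le\theta^5$. The subgroup
$$\Gamma_1=\{g\in\Gamma:[g,b]\in K\}$$
has index at most $\lambda^2$ in $G$ and contains all conjugates of $b$. For $g\in\Gamma_1$ the commutator $\psi(g)=[g,b]$ lies in $K\cap\Gamma=A$, which is central in $\Gamma$. So $\psi:\Gamma_1\to A$ is a homomorphism, and $[g^i,b^j]=\psi(g)^{ij}$.

\emph{Step 3: $\psi$ is trivial.} Every element of $\Gamma_1$ is a product of at most $D$ elements of $\Gamma_1\cap B(2\lambda^2)$. By Lemma \ref{lem:abelian}(c), every value of $\psi$ is a product of at most $2L$ powers $\psi(s)^n$, with $s$ in this set and $1\le n\le D$. Putting $k=\lfloor\sqrt n\rfloor$ we have
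$$\psi(s)^n=[s^k,b^k]\,[s^{n-k^2},b]\in B(10\theta^5\sqrt D).$$
So $\psi(\Gamma_1)\subset B(20L\theta^5\sqrt D)$. This subgroup of $A$ is centralized by $\Gamma$, so its normal closure is the product of at most $\lambda$ of its conjugates by elements of $B(\lambda)$. The closure lies in $B(\theta^6\sqrt D)$ and is therefore trivial.

We have shown that $b$ commutes with $\Gamma_1$. So the conjugates of $b$ commute with each other, number at most $\lambda^2$, and lie in $\Gamma\cap B(\theta^6)$. Together with $A$ they generate an admissible subgroup larger than $A$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
By Lemma \ref{lem:reduce} there is a normal subgroup $H\subset B(\theta^8r)$ such that $G/H$ is $\theta^7r$-reduced on $X/H$. Apply Proposition \ref{prop:self} and Lemma \ref{lem:index} to a maximal admissible subgroup of $G/H$.
\end{proof}

\subsection{Construction of the torus}\label{sec:torus}

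\begin{proof}[Proof of Theorem \ref{thm:main}]
By the previous proof, $X$ is within distance $\theta^8r$ of a graph $Y=X/H$ on which an abelian group $A$ acts freely with at most $\lambda$ orbits. Every orbit meets the ball of radius $\lambda$ about $o$, and $Ao$ is $\lambda$-dense.

\emph{Step 1: a weighted word metric.} Put $w(a)=\min_{y\in Y}d(y,ay)$ and $S=\{a\ne1:w(a)\le\lambda\}$. Let $\|a\|$ be the least value of $\sum w(s_i)$ over all factorizations $a=\prod s_i$ with $s_i\in S$. We claim that
\begin{equation}\label{eq:weight}
\|a\|\le w(a)\le d(o,ao)\le\|a\|+2\lambda^2.
\end{equation}
The first inequality, which includes the fact that $S$ generates $A$, follows by induction on $w(a)$. If $w(a)>\lambda$, a geodesic from $y$ to $ay$ of length $w(a)$ contains distinct vertices $y'$ and $sy'$, in this order, among its first $\lambda+1$ vertices. Then $s\in S$. Cutting out this segment and translating the rest by $s^{-1}$ shows that $w(s)+w(s^{-1}a)\le w(a)$.

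For the last inequality, note that $d(y,sy)$ depends only on $s$ and on the orbit of $y$. Sort the factors $s_i$ according to an orbit on which $w(s_i)$ is attained. This gives $a=a_1\cdots a_k$ with $k\le\lambda$, and vertices $y_j$ within $\lambda$ of $o$, such that $\sum d(y_j,a_jy_j)\le\|a\|$. Now $d(o,a_jo)\le d(y_j,a_jy_j)+2\lambda$, and \eqref{eq:weight} follows.

\emph{Step 2: the torus.} Let $\rho=2Lr\omega$ and $\Xi=\Xi(S,\rho)$. Its rank $m$ is at most $L/\log(r\omega)$. The space $E=\Hom(\Xi,\R)$ is spanned by the evaluations $\hat s$ at the elements $s\in S$. Give it the norm
$$\|z\|=\min\Bigl\{\sum_s|c_s|\,w(s):\ z=\sum_sc_s\hat s\Bigr\},$$
and put $\T=E/\Hom(\Xi,\Z)=\Hom(\Xi,\R/\Z)$. Each element of $\Xi$ reduces modulo $1$ to a character of $A$. So $s\mapsto\hat s$ extends to a homomorphism $\phi:A\to\T$, and $\|\phi(a)\|\le\|a\|$.

The minimum defining $\|z\|$ is attained with at most $m$ non-zero coefficients $c_s$. Round them towards zero to integers $n_s$, and put $a_z=\prod s^{n_s}$ and $z'=z-\sum n_s\hat s$. Then
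$$\|a_z\|\le\|z\|,\qquad\|z'\|\le m\lambda,\qquad|z'(\tilde\chi|_S)|\le m/\rho\le1/4\quad\text{for }\chi\in\X(S,\rho).$$
In particular $\phi(A)$ is $m\lambda$-dense in $\T$. If $z$ is a shortest lift of $\phi(a)$, then $z'$ is a lift of $\phi(aa_z^{-1})$. So Lemma \ref{lem:abelian}(b) gives $\|aa_z^{-1}\|\le10\rho L^2\lambda\le\lambda^2r$. Hence
$$\|\phi(a)\|\le\|a\|\le\|\phi(a)\|+\lambda^2r.$$
With \eqref{eq:weight} this shows that $\dGH(Y,\T)\le\theta r$, and so $\dGH(X,\T)\le\theta^9r\le\Lambda(N)r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
In both cases $\Lambda(|X_n|)=D_n^{o(1)}$. For (i), take $r=\sqrt{D_n}$ in Theorem \ref{thm:main}.

For (ii), take $r=D_n^{1-\eps}$, where $0<\eps<1/2$ and $q/(1-\eps)<\lfloor q\rfloor+1$. For large $n$ we obtain tori of dimension at most $q$ at distance $o(D_n)$ from $X_n$. Rescale them by $D_n$ and pass to a subsequence on which the dimension $m$ is constant. After linear changes of coordinates given by John's theorem, we may assume that the norms on $\R^m$ converge to a norm, and that the lattices converge to a closed subgroup $\Delta$ in the Chabauty topology. Since the diameters are bounded, $\Delta$ is cocompact and the tori converge to the flat torus $\R^m/\Delta$.
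\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

\subsection{A counterexample to a polylogarithmic error}

The construction uses a permutation of small degree and large order, as in Landau's function. It has an effect similar to that of a lamplighter group: each position on a long cycle has its own direction in which one can travel unusually fast.

Let $p_1,\dots,p_k$ be distinct primes, where $k\ge2$. Put
$$n=\prod p_i,\qquad m=\sum p_i,\qquad h=\lfloor n/2\rfloor,\qquad t=2kh.$$
Let $\Omega$ be the disjoint union of the cycles $\Z/p_i\Z$, and let $A=(\Z/5t\Z)^\Omega$. For $j\in\Z/n\Z$, let $u_j\in A$ be the indicator function of the $k$ points $j\bmod p_i$. The graph $X$ has vertex set $A\times\Z/n\Z$, and $(a,j)$ is joined to
\begin{itemize}
\item $(a,j\pm1)$;
\item $(a\pm u_j,j)$;
\item $(a+e,j)$, for each non-zero $e$ with values in $\{0,\pm1\}$ supported on a single cycle.
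\end{itemize}
It is a Cayley graph of $A\rtimes\Z/n\Z$, where the generator of $\Z/n\Z$ rotates every cycle. It has $N=n(5t)^m$ vertices, and its diameter satisfies $h\le D\le h+5kt/2\le6k^2h$.

\begin{proposition}\label{prop:lower}
For every flat torus $\T$ we have $\dGH(X,\T)\ge h/(20k)\ge D/(120k^3)$.
\end{proposition}
\begin{proof}
Suppose not, and put $\eps=h/(5k)$. Then there is a correspondence between $X$ and $\T$ of distortion less than $\eps/2$. Consider the vertices
$$x=(0,0),\qquad y=(0,h),\qquad z_\pm=(\pm tu_0,0).$$
They satisfy $d(x,y)=h$, $d(x,z_\pm)=t$ and $d(z_+,z_-)=2t$. In $\T$, translate the points corresponding to $z_\pm$ by the difference of the points corresponding to $y$ and $x$. Coming back to $X$, we find vertices $w_\pm$ with
\begin{equation}\label{eq:par}
d(z_\pm,w_\pm)\le h+\eps,\qquad d(y,w_\pm)\le t+\eps,\qquad d(w_+,w_-)\ge2t-\eps.
\end{equation}

The geodesics from $y$ and $z_+$ to $w_+$ stay within distance $2t$ of $x$, where the coordinates of $a$ can be regarded as integers in $[-2t,2t]$. Let $\psi(a,j)$ be the average of the $k$ coordinates of $a$ at the origins of the cycles. A step $\pm u_0$ taken at position $j=0$ changes $\psi$ by $\pm1$. Every other step changes it by at most $1-1/k$, and steps of the first type do not change it.

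Consider a geodesic from $y$ to $w_+$. If it visits position $0$, it makes at least $h$ steps of the first type, so $\psi(w_+)\le t+\eps-h$. If not, then $\psi(w_+)\le(1-1/k)(t+\eps)\le t+\eps-2h$. In both cases $\psi(z_+)-\psi(w_+)\ge h-\eps$.

Now consider a geodesic from $z_+$ to $w_+$. Let $l\le h+\eps$ be its length, and let $l'$ be the number of its steps other than a step $-u_0$ at position $0$. Then $h-\eps\le l-l'/k$, so $l\ge h-\eps$ and $l'\le2k\eps$. Deleting the $l-l'$ steps $-u_0$ leaves a path of length $l'$ from $((t-l+l')u_0,0)$ to $w_+$. Hence
$$d(x,w_+)\le t-l+2l'\le t-h+(4k+1)\eps.$$
The same bound holds for $w_-$, by the symmetry $a\mapsto-a$. With \eqref{eq:par} we obtain $2h\le(8k+3)\eps$, that is, $10k\le8k+3$. This is false for $k\ge2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For (i), take the first $k$ primes. Chebyshev's estimates give $\log D\asymp\log n\asymp k\log k$ and $m\asymp k^2\log k$, so $\log N\asymp k^3\log^2k$. Hence $\log D\asymp(\log N\log\log N)^{1/3}$. By Proposition \ref{prop:lower}, the distance to every flat torus is at least $D^{3/4}$ for large $k$, which gives (i).

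For (ii), fix $k\ge a+2$ and take $k$ primes in $[y,2^ky]$, with $y\to\infty$. Then $D\ge y^k/3$ and $\log N=O_k(y\log y)$. So $D\ge(\log N)^a$ for large $y$, and Proposition \ref{prop:lower} applies.
\end{proof}

\subsection{The Heisenberg group}\label{sec:heis}

Let $X_n$ be the Cayley graph of the Heisenberg group over $\Z/n\Z$ with respect to the elementary matrices. Suppose that $\dGH(X_n,\T_n)=o(\sqrt n)$ for some flat tori $\T_n$. Choose $s_n\to\infty$ with $s_n=o(\sqrt n)$ and $\dGH(X_n,\T_n)=o(s_n)$.

Balls of radius $O(s_n)$ in $X_n$ are eventually isometric to balls in the integer Heisenberg group. By Pansu's theorem \cite{Pa}, the graphs rescaled by $s_n$ converge, as pointed spaces, to the real Heisenberg group with a Carnot--Carath\'eodory metric. This space is homeomorphic to $\R^3$ and has Hausdorff dimension $4$.

It is also an ultralimit of the rescaled tori, hence an abelian group with an invariant geodesic metric. Being homeomorphic to $\R^3$, this group is $\R^3$, and the metric comes from a norm (see \cite[\S2.2]{BFT}). So the Hausdorff dimension is $3$, a contradiction.

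\section{Open problems}\label{sec:open}

\subsection{The size of the error}

Can $\Lambda(N)$ be replaced by $\exp((\log N)^{1/3+o(1)})$ in Theorem \ref{thm:main}? In our proof the exponent $1/2$ arises in several places. The one that seems hardest to improve is the pigeonhole argument in Lemma \ref{lem:step}, which needs $e^{O(m^2)}$ group elements to find a small rotation of $\R^m$. Any lowering of the threshold in Proposition \ref{prop:abelian} would also improve Corollary \ref{cor:simple}.

If one asks only for an error that is small compared with the diameter, we expect that Theorem \ref{thm:lower}(ii) identifies the right threshold.

\begin{conjecture}
Let $X_n$ be finite connected vertex transitive graphs with diameters $D_n\to\infty$ such that $\log D_n/\log\log|X_n|\to\infty$. Then there are flat tori $\T_n$ with $\dGH(X_n,\T_n)=o(D_n)$.
\end{conjecture}

\subsection{Polynomial volume}

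Two questions remain in the range of \cite{BFT}.
\begin{itemize}
\item For $N\le D^q$ our error is $D^{1/2+o(1)}$. Is there an effective bound $C(q)\sqrt D$?
\item Do Theorems \ref{thm:main} and \ref{thm:alg} hold with $N$ replaced by $N/\deg(X)$, as the hypotheses of \cite{BT,TT2} suggest? Proposition \ref{prop:order} fails in that generality, already for cyclic groups of prime order.
\end{itemize}

\end{document}
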